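\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathrm e}
\newcommand{\sn}{\mathsf n}
\newcommand{\sh}{\mathsf h}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Polynomial ergodic averages on nilpotent groups]{Noncommutative maximal inequalities for polynomial ergodic averages on nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let finitely many trace-preserving automorphisms of a semifinite von Neumann algebra generate a nilpotent group of any step. We prove that their polynomial ergodic averages satisfy a strong maximal inequality on $L_p$ for all $1<p<\infty$, uniformly in the coefficients of the polynomials. The averages converge bilaterally almost uniformly, and almost uniformly when $p\ge2$. This extends the theorem of Hong, Li, Ricard and Wang for one automorphism. For commutative algebras it gives the linear case of the Furstenberg--Bergelson--Leibman conjecture, previously known up to step two.
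\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

Bourgain \cite{Bo} proved that ergodic averages along an integer polynomial converge almost everywhere for functions in $L_p$, $p>1$. His theorem has since been made noncommutative in two different senses.

In the first, the measure space becomes a von Neumann algebra. The $L_p$ theory of ordinary ergodic averages is due to Junge and Xu \cite{JX07}, and that of ball averages on groups to Hong, Liao and Wang \cite{HLW}. For polynomial averages, Chen, Hong and Wang \cite{CHW} obtained a maximal inequality when $p>(1+\sqrt5)/2$. Hong, Li, Ricard and Wang \cite{HLRW} recently reached all $p>1$ for one automorphism, together with bilateral almost uniform convergence. Averages along the primes are treated in \cite{HW}.

In the second, the acting group is no longer abelian. The linear case of the Furstenberg--Bergelson--Leibman conjecture \cite[Section 5.5]{BL} predicts almost everywhere convergence of polynomial averages for every nilpotent group of measure-preserving transformations. Ionescu, Magyar, Mirek and Szarek \cite{IMMS} proved it in step two, and identified the lack of a Weyl inequality as the obstacle in higher step. To our knowledge, step three was open even for bounded functions on a probability space.

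This paper treats both extensions at once, in every step. Let $\N$ be a von Neumann algebra with a normal faithful semifinite trace $\tau$. Let $\gamma_1,\dots,\gamma_\nu$ be trace-preserving automorphisms generating a nilpotent group of step at most $\mathsf S$. Let $P_1,\dots,P_\nu:\Z^r\to\Z$ be polynomials of degree at most $\mathsf D$. With $[N]=\{1,\dots,N\}$, put
\[
 \gamma(n)=\gamma_1^{P_1(n)}\cdots\gamma_\nu^{P_\nu(n)},\qquad
 A_Nf=\frac1{N^r}\sum_{n\in[N]^r}\gamma(n)f .
\]

\begin{theorem}\label{main}
Let $1<p<\infty$ and $f\in L_p(\N)$. The following hold, with $C$ depending only on $p,\mathsf S,\mathsf D,\nu,r$.
\begin{enumerate}
\item[(i)] $\|(A_Nf)_{N\ge1}\|_{L_p(\N;\ell_\infty)}\le C\|f\|_p$.
\item[(ii)] $A_Nf$ converges in $L_p(\N)$ and bilaterally almost uniformly.
\item[(iii)] If $p\ge2$, the convergence is almost uniform. If $p=2$, then for every $\lambda>0$ there is a projection $e\in\N$ with
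\[
 \tau(1-e)\le C\lambda^{-2}\|f\|_2^2,\qquad \sup_N\|(A_Nf)e\|_\infty\le\lambda .
\]
\end{enumerate}
\end{theorem}

The case $\nu=r=1$ of (i) and (ii) contains \cite[Theorem 1.1]{HLRW}. The case $\N=L_\infty(X)$ proves the linear conjecture. The endpoint $p=2$ of (iii) appears to be new even for one automorphism. For ordinary averages it follows from a weak $(1,1)$ inequality, which is false here.

Each restriction in the theorem meets a known obstruction. Pointwise convergence along the squares fails in $L_1$ \cite{BM}. Convergence can fail for solvable groups \cite{BL}. Almost uniform convergence can fail for $p<2$ even for ordinary ergodic averages \cite{HR}. We do not address the multilinear conjecture.

The proof keeps Bourgain's division into small and large scales, as do \cite{HLRW,IMMS}. It has three main ingredients.

i) Section~\ref{weyl} proves a Weyl inequality in every step. As in \cite{IMW,IMMS}, we study a high power of $T^*T$, where $T$ is the averaging operator. We never compute its phases. An observation of Glazer and Hendel \cite{GH} shows that their singular locus has large codimension, which is all that Birch's method \cite{Bi} requires. We then decompose this power in $\ell_1$ and return to $T$ by functional calculus. The result, Proposition~\ref{dec}, replaces the iteration along the central series in \cite{IMMS}.

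ii) Section~\ref{moment} gives a Rosenthal-type inequality for positive operators. It takes the place of the extrapolation theorem and the partition combinatorics of \cite{HLRW}. In Section~\ref{local} it yields the nilpotent form of the localized estimate \cite[Lemma 7.32]{Bo}, \cite[Proposition 1.2]{HLRW}. Almost invariance under congruence subgroups replaces the Fourier supports used there.

iii) Section~\ref{major} treats large scales by composing the averages with positive kernels on congruence subgroups. The $L_2$ errors are controlled by square functions, which is what permits one-sided estimates at $p=2$.

\smallskip\noindent\textbf{Notation.} Constants $C$, and those implicit in $\lesssim$, may depend on $\mathsf S,\mathsf D,\nu,r$ and on the exponents under discussion. They never depend on the algebra, the action, the scales or the moduli. We write $\ee(t)=e^{2\pi it}$, and $\|t\|$ for the distance from a real number $t$ to $\Z$.

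\section{Preliminaries}

\subsection{Noncommutative maximal norms}
The norm of a family $(x_i)$ in $L_p(\N;\ell_\infty)$ is the infimum of $\|a\|_{2p}\sup_i\|y_i\|_\infty\|b\|_{2p}$ over factorizations $x_i=ay_ib$. It is the supremum of the norms of the finite subfamilies. For self-adjoint $x_i$ it equals $\inf\{\|a\|_p:-a\le x_i\le a\text{ for all }i\}$.

Positive maps $(S_i)$ have \emph{strong type} $p$ if $\|(S_if)\|_{L_p(\N;\ell_\infty)}\le C\|f\|_p$. They have \emph{weak type} $p$ if for all $f\ge0$ and $\lambda>0$ there is a projection $e$ with $\tau(1-e)\le(C\|f\|_p/\lambda)^p$ and $eS_i(f)e\le\lambda$ for all $i$. We use two theorems of \cite{JX07}. The spaces $L_p(\N;\ell_\infty)$ form a complex interpolation scale. For positive contractions of $\N$, weak type $p_0$ implies strong type $p$ for $p_0<p<\infty$, with a constant depending only on $p_0$, $p$ and the weak type constant. By duality, strong type $p$ gives
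\begin{equation}\label{dual}
 \Big\|\sum_iS_i^*x_i\Big\|_{p'}\le C\Big\|\sum_ix_i\Big\|_{p'}\qquad(x_i\ge0).
\end{equation}

A sequence $x_N$ tends to $0$ \emph{almost uniformly} (a.u.) if there are projections $e$ with $\tau(1-e)$ arbitrarily small and $\|x_Ne\|_\infty\to0$. \emph{Bilateral} almost uniform (b.a.u.) convergence uses $ex_Ne$ instead.

For a family $x=(x_i)$ in $L_2(\N)$ we use the column norm
\[
 \|x\|_c=\inf\{\|a\|_1^{1/2}:x_i^*x_i\le a\text{ for all }i\}.
\]
Its weak form $\|x\|_{wc}$ is the infimum of all $C$ such that, for each $\lambda>0$, some projection $e$ satisfies $\tau(1-e)\le C^2\lambda^{-2}$ and $\sup_i\|x_ie\|_\infty\le\lambda$. We have $\|x\|_{wc}\le\|x\|_c\le(\sum_i\|x_i\|_2^2)^{1/2}$. For self-adjoint families, $\|x\|_{L_2(\N;\ell_\infty)}\le\|x\|_c$. Splitting $\lambda$ in proportion to the terms on the right and intersecting projections gives
\begin{equation}\label{subadd}
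 \Big\|\sum_sx^{(s)}\Big\|_{wc}^{2/3}\le\sum_s\|x^{(s)}\|_{wc}^{2/3}.
\end{equation}
Call a sequence $(x_N)$ \emph{null} if $\|x_N\|_2\to0$ and $\|(x_N)_{N\ge N_0}\|_{wc}\to0$ as $N_0\to\infty$. Null sequences tend to $0$ a.u. Square summable sequences are null.

\subsection{The universal group}
We lift the problem to a group with dilations, as is done in step two in \cite{IMMS}. Assume $\mathsf S,\mathsf D\ge1$. Let $\mathfrak f$ be the free real nilpotent Lie algebra of step $\mathsf S$ on generators $X_\beta$, where $\beta\in\Z_{\ge0}^r$ and $1\le|\beta|\le\mathsf{SD}$. Grade it by giving $X_\beta$ weight $|\beta|$. The Baker--Campbell--Hausdorff formula makes $\mathfrak f$ a group, with identity $0$ and $x^{-1}=-x$.

Let $L_0$ be a common denominator of the coefficients of that formula up to order $\mathsf S$. Let $\Gamma$ be the additive span of the elements $L_0^{1-\ell}Y$, where $Y$ is an iterated bracket of $\ell\ge1$ generators. Then $[\Gamma,\Gamma]\subset L_0\Gamma$, so $\Gamma$ is a subgroup. Choose a homogeneous basis of $\Gamma$ containing the $X_\beta$, with weights $w_1,\dots,w_d$. Put $w=\max w_i$ and $\sh=\sum w_i$. Then $\Gamma=\Z^d$ and
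\begin{equation}\label{law}
 (xy)_i=x_i+y_i+p_i(x,y).
\end{equation}
Here $p_i$ has integer coefficients and is homogeneous of weight $w_i$, and each of its monomials involves both $x$ and $y$. Consequently $\Gamma_q=q\Z^d$ is a normal subgroup whose cosets are the additive cosets.

The dilations $t\circ x=(t^{w_i}x_i)_i$ are automorphisms of $\mathfrak f$. The map
\[
 g:\Z^r\to\Gamma,\qquad g(n)=\sum_\beta n^\beta X_\beta,
\]
satisfies $g(tn)=t\circ g(n)$. An \emph{action} will mean a homomorphism $\pi$ from $\Gamma$ to the trace-preserving automorphisms of a semifinite von Neumann algebra.

\begin{lemma}\label{lift}
There is an integer $W=W(\mathsf S,\mathsf D,\nu,r)\ge1$ with the following property. For each $b\in\Z^r$ there is an action $\pi_b$ on $\N$ such that $\gamma(Wn+b)=\pi_b(g(n))\gamma(b)$ for all $n\in\Z^r$.
\end{lemma}

\begin{proof}
Let $F$ be the free nilpotent group of step $\mathsf S$ on $z_1,\dots,z_\nu$, and $\mathfrak g$ its rational Mal'cev Lie algebra. Put $z(n)=z_1^{P_1(n)}\cdots z_\nu^{P_\nu(n)}$. Then
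\[
 \log\big(z(n+b)z(b)^{-1}\big)=\sum_{1\le|\beta|\le\mathsf{SD}}n^\beta Y_\beta,\qquad Y_\beta\in\mathfrak g .
\]
The coefficients of $P_i(\cdot+b)$ lie in $\frac1{\mathsf D!}\Z$. Hence the Lie homomorphism $\phi_b:X_\beta\mapsto Y_\beta$ maps $\Gamma$ into a finitely generated additive subgroup $\Lambda\subset\mathfrak g$ that depends neither on $b$ nor on the $P_i$. By Mal'cev's theory, $W\Lambda\subset\log F$ for some $W\ge1$; see \cite[Chapter 6]{Se}. Since $W\circ\Gamma\subset W\Gamma$, the map $x\mapsto\exp\phi_b(W\circ x)$ is a homomorphism $\Gamma\to F$. It sends $g(n)$ to $z(Wn+b)z(b)^{-1}$. Compose it with $z_i\mapsto\gamma_i$.
\end{proof}

Put $|x|=\max_i(\eta_i|x_i|)^{1/w_i}$. Following Guivarc'h, choose the constants $\eta_i\in(0,1]$ in order of increasing weight, so small that $\eta_i|p_i(x,y)|\le\sum_{0<a<w_i}|x|^a|y|^{w_i-a}$. Then $|xy|\le|x|+|y|$. Let $B_q(t)=\{x\in\Gamma_q:|x|\le t\}$ and $B(t)=B_1(t)$. These sets are boxes, and $\#B_q(t)\simeq\prod_i(1+t^{w_i}/q)$. In particular they are doubling, uniformly in $q$. Also $t^{-\sh}\#B(t)$ has a positive limit, so the $B(t)$ are F\o lner sets.

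\subsection{Averaging kernels}
For finitely supported $\mu:\Gamma\to\mathbb C$, write $\pi(\mu)=\sum_x\mu(x)\pi(x)$ and $\wt\mu(x)=\overline{\mu(x^{-1})}$. Let $\mu^{(q)}$ be the image of $\mu$ on $\Gamma/\Gamma_q$. Let $\|\mu\|_*$ be the norm of left convolution by $\mu$ on $\ell_2(\Gamma)$. Since $\Gamma$ is amenable, $\|\pi(\mu)\|_{L_2\to L_2}\le\|\mu\|_*$ for every action. Our main object is
\[
 K_N=N^{-r}\sum_{n\in[N]^r}\delta_{g(n)},
\]
which is supported in $B(CN)$.

Let $V_{Q,t}$ be the uniform probability measure on $B_Q(t)$. Let $U_{Q,t}$ be the probability measure on $\Gamma_Q$ proportional to $(1-|x|/t)_+$. Both are symmetric, and $U_{Q,t}\lesssim V_{Q,t}$. The triangle inequality, doubling and normality give, for $U=U_{Q,t}$,
\begin{equation}\label{inv}
 \|\delta_y*U-U\|_1\lesssim\frac{|y|}t\quad(y\in\Gamma_Q),\qquad
 \|\delta_y*U-U*\delta_y\|_1\lesssim\frac{|y|}t\quad(y\in\Gamma).
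\end{equation}
If $u$ is the uniform probability measure on $\Gamma_Q\Gamma_q/\Gamma_q$, then
\begin{equation}\label{equi}
 \|K_N^{(q)}-K_q^{(q)}\|_1\lesssim q/N,\qquad \|U_{Q,t}^{(q)}-u\|_1\lesssim qQ/t .
\end{equation}
The first bound holds because $g(n)$ modulo $q$ depends only on $n$ modulo $q$. For the second, average \eqref{inv} over coset representatives $y\in B_Q(CqQ)$.

\begin{lemma}\label{HL}
For every action, the families $(\pi(V_{Q,t}))_{t\ge Q}$ and $(\pi(U_{Q,t}))_{t\ge Q}$ have weak type $1$ and strong type $p$ for $1<p<\infty$, uniformly in $Q$. For $f\in L_2$,
\[
 \|(\pi(U_{Q,2^k})f)_{2^k\ge Q}\|_{wc}\lesssim\|f\|_2 .
\]
Moreover $(\pi(U_{Q,2^k})f-\mathsf E_Qf)_k$ is null, where $\mathsf E_Q$ is the orthogonal projection onto the $\Gamma_Q$-invariant vectors.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.1]{HLW}, averages over doubling, asymptotically invariant balls have weak type $1$ and strong type $p$. This covers $V_{1,t}$.

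Let $\Sigma=\{z\in\Gamma_Q:0\le z_i<Q^{w_i}\}$. By \eqref{law}, each $x\in B_Q(t)$ can be written as $(Q\circ y)z$ with $y\in\Gamma$ and $z\in\Sigma$. If $t\ge Q$, then $|y|\le Ct/Q$ and $\#B_Q(t)\simeq\#B(Ct/Q)\,\#\Sigma$. Thus, for $f\ge0$,
\[
 \pi(V_{Q,t})f\lesssim\pi'(V_{1,Ct/Q})f',\qquad \pi'(y)=\pi(Q\circ y),\quad f'=\frac1{\#\Sigma}\sum_{z\in\Sigma}\pi(z)f .
\]
This proves the first assertion. The second follows from weak type $1$ and $|\pi(U)f|^2\le\pi(U)|f|^2$. The last is trivial for invariant $f$. For $f=\pi(y)h-h$ with $y\in\Gamma_Q$, the sequence is square summable by \eqref{inv}. Such vectors span a dense subspace, and the weak bound extends the conclusion to $L_2$.
\end{proof}

For an isometric representation $\pi$ of $\Gamma$ on a Banach space, we measure almost invariance by
\[
 [h]_{q,t}=\|h\|+\sup_{0\ne y\in\Gamma_q}\frac t{|y|}\,\|\pi(y)h-h\| .
\]
For kernels this refers to left translation on $\ell_1(\Gamma)$. Thus $[U_{Q,t}]_{Q,t}\lesssim1$ and $[\varphi*\mu]_{q,t}\le[\varphi]_{q,t}\|\mu\|_1$.

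\begin{lemma}\label{cancel}
If $\mu$ is supported in $B(u)$, then $\|\pi(\mu)h\|\le\big(\|\mu^{(q)}\|_1+2\|\mu\|_1u/t\big)[h]_{q,t}$.
\end{lemma}

\begin{proof}
In each coset of $\Gamma_q$ that meets $B(u)$, fix a point $z\in B(u)$. For $x\in B(u)$ in that coset, $z^{-1}x\in B_q(2u)$. Hence $\|\pi(x)h-\pi(z)h\|\le2ut^{-1}[h]_{q,t}$. Replace each $x$ by its $z$.
\end{proof}

\section{A Weyl inequality in arbitrary step}\label{weyl}

The following proposition is the only information on exponential sums used later.

\begin{proposition}\label{dec}
There is $C_0$ such that, for all $N\ge1$ and $R\ge2$, there is a decomposition into finitely supported kernels
\[
 \wt K_N=\sum_{q\le R^{C_0}}\varphi_q+\rho,\qquad[\varphi_q]_{q,N}\le R^{C_0},\qquad\|\rho\|_*\le R^{-1}.
\]
\end{proposition}

Let $\K_N=(\wt K_N*K_N)^{*m}$ and $\sn=2mr$. This measure is the law of
\[
 \Phi_m(x)=g(x_1)^{-1}g(x_2)\cdots g(x_{2m-1})^{-1}g(x_{2m})
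\]
for $x$ uniform in $[N]^{\sn}$. The $i$th coordinate $\Phi^i$ of $\Phi_m$ is a form of degree $w_i$ with integer coefficients. We use the ordinary Fourier transform on $\Z^d$, and define for $\theta\in\mathbb T^d$
\[
 \widehat\K_N(\theta)=N^{-\sn}\sum_{x\in[N]^\sn}\ee(\theta\cdot\Phi_m(x)),\qquad
 H_N(\theta)=\min_{q\ge1}\max_i\max\{q,N^{w_i}\|q\theta_i\|\}.
\]

\begin{proposition}\label{Weyl}
There is $m$ such that $|\widehat\K_N(\theta)|\lesssim H_N(\theta)^{-d-2}$ for all $N$ and $\theta$.
\end{proposition}

We first deduce Proposition~\ref{dec} from this bound.

\subsection{The decomposition of the kernel}
\begin{proof}[Proof of Proposition~\ref{dec}]
\emph{Step 1: decomposing $\K_N$.} The set $\{H_N\le X\}$ has measure $O(X^{d+1}N^{-\sh})$. Hence, for $X\ge1$,
\[
 \int|\widehat\K_N|\lesssim N^{-\sh},\qquad\int_{H_N>X}|\widehat\K_N|\lesssim X^{-1}N^{-\sh}.
\]
Partition $\{H_N\le X\}$ into sets $\mathfrak M_q$, $q\le X$, on which $\|q\theta_i\|\le XN^{-w_i}$ for all $i$. Let $B(CN)$ contain the support of $\K_N$, and put $\zeta(x)=\min\{1,(2-|x|/(CN))_+\}$. Define
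\[
 \psi_q(x)=\zeta(x)\int_{\mathfrak M_q}\widehat\K_N(\theta)\ee(-\theta\cdot x)\,d\theta .
\]
Fourier inversion and $\#B(2CN)\lesssim N^\sh$ give
\begin{equation}\label{l1dec}
 \Big\|\K_N-\sum_{q\le X}\psi_q\Big\|_1\lesssim X^{-1}.
\end{equation}
Let $y\in B_q(N)$ and $|x|\lesssim N$. By \eqref{law}, $(yx)_i-x_i$ is a multiple of $q$ of size $O(|y|N^{w_i-1})$. Therefore $|\ee(\theta\cdot yx)-\ee(\theta\cdot x)|\lesssim X|y|/N$ on $\mathfrak M_q$. Also $|\zeta(yx)-\zeta(x)|\lesssim|y|/N$. Since $\|\psi_q\|_1\lesssim1$, which handles $|y|>N$, we get $[\psi_q]_{q,N}\lesssim X$.

\emph{Step 2: returning to $K_N$.} Let $L=\lceil8m^2R^2\rceil$ and $\chi(t)=(\sum_{i<L}(1-t)^i)^{2m}$. For $0\le t\le1$,
\[
 0\le\chi(t)\le L^{2m},\qquad 0\le1-t^{2m}\chi(t)\le2m(1-t)^L .
\]
Put $Z=\chi(\wt K_N*K_N)*\K_N$, with powers taken in the convolution algebra. By the spectral theorem,
\[
 \|\wt K_N-\K_N*Z*\wt K_N\|_*^2\le4m^2\sup_{0\le t\le1}t(1-t)^{2L}\le(2R)^{-2}.
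\]
Step 1 gives $\|\K_N\|_\infty\lesssim N^{-\sh}$, so $\|Z\|_2\le L^{2m}\|\K_N\|_2\lesssim L^{2m}N^{-\sh/2}$. As $Z$ is supported in $B(CLN)$, Cauchy--Schwarz gives $\|Z\|_1\lesssim L^{2m+\sh/2}$. This bound is polynomial in $R$. Take $X$ to be a large fixed power of $R$ in \eqref{l1dec}, and set $\varphi_q=\psi_q*Z*\wt K_N$.
\end{proof}

\begin{corollary}\label{cor}
Let $Q_s=(2^s)!$. There is $0<c<1$ for which the following hold.
\begin{enumerate}
\item[(a)] If $N\ge2^k$, then $\|K_N*(\delta_0-U_{Q_s,2^{k-s}})\|_*\lesssim2^{-cs}$.
\item[(b)] Suppose that $\mu$ is supported in $B(u)$, $\|\mu\|_1\lesssim1$, and $\|\mu^{(q)}\|_1\lesssim q\eps$ for all $q$. Then $\|\mu*\wt K_N\|_*\lesssim(\eps+u/N)^c$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $R^{C_0}\le2^s$, every modulus in Proposition~\ref{dec} divides $Q_s$. The adjoint of the kernel in (a) then has norm at most $R^{2C_0}2^{-s}+2R^{-1}$. In (b), Lemma~\ref{cancel} gives the bound $R^{3C_0}(\eps+u/N)+R^{-1}$ up to a constant. Optimize in $R$. Both claims are trivial when the optimal $R$ is less than $2$.
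\end{proof}

\subsection{The exponential sums}
The first lemma is a case of an observation in \cite{GH}.

\begin{lemma}\label{codim}
For every $\kappa\ge1$ there is $m\ge\kappa$ such that $\{x\in\mathbb C^\sn:\operatorname{rank}D\Phi_m(x)<d\}$ has codimension at least $\kappa$.
\end{lemma}

\begin{proof}
The Zariski closures of the images of the $\Phi_m$ in $\mathfrak f_{\mathbb C}$ are irreducible. They increase with $m$, because $g(0)=0$. Hence they are all equal to some $Y$ for $m\ge m_0$. The set $Y$ is stable under products and inverses. It is thus a connected algebraic subgroup, that is, a Lie subalgebra. It contains every $g(x)$, hence every $X_\beta$, so $Y=\mathfrak f_{\mathbb C}$.

It follows that $\Phi_{m_0}$ is a submersion outside a proper subvariety $Y_0$. Now
\[
 \Phi_{\kappa m_0}(x^1,\dots,x^\kappa)=\Phi_{m_0}(x^1)\cdots\Phi_{m_0}(x^\kappa)
\]
is a submersion as soon as one factor is, since translations are diffeomorphisms. Its critical set therefore lies in $Y_0^\kappa$.
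\end{proof}

Next is Birch's lemma \cite{Bi}. We include the proof because we cannot afford the usual logarithmic loss.

\begin{lemma}\label{Birch}
Let $F_1,\dots,F_{d'}$ be integer forms of degree $j\ge2$ in $\sn$ variables. Suppose that their Jacobian has rank less than $d'$ only on a set of codimension at least $\kappa$ in $\mathbb C^\sn$. Let $\alpha\in\mathbb R^{d'}$, let $G$ be a real polynomial of degree less than $j$, and let $\mathcal B\subset\Z^\sn$ be a box with at most $T$ points on each side. Let $2\le L\le T$. Then either
\[
 S:=T^{-\sn}\Big|\sum_{y\in\mathcal B}\ee(\alpha\cdot F(y)+G(y))\Big|\lesssim L^{-\kappa/2^j},
\]
or there is $1\le q\lesssim L^{d'(j-1)}$ with $\|q\alpha_i\|\lesssim L^{d'(j-1)}T^{-j}$ for all $i$. The constants depend only on $F$.
\end{lemma}

\begin{proof}
For $h=(h_1,\dots,h_{j-1})\in(\Z^\sn)^{j-1}$, let $\Psi_l(h)=\partial_{h_1}\cdots\partial_{h_{j-1}}\partial_{y_l}F\in\Z^{d'}$. Weyl differencing $j-1$ times, followed by one more application of Cauchy--Schwarz, gives
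\[
 S^{2^j}\lesssim T^{-\sn(j-1)}\sum_{|h|_\infty<T}\prod_{l=1}^\sn\min\{1,(T\|\alpha\cdot\Psi_l(h)\|)^{-2}\}.
\]
Fix $h_1,\dots,h_{j-2}$ and an orthant for $h_{j-1}$. Consider those $h_{j-1}$ for which $(\alpha\cdot\Psi_l(h))_l$ lies modulo $1$ in a given half-open cube of side $1/T$. Their differences have size less than $T$ and satisfy $\|\alpha\cdot\Psi_l\|<1/T$ for all $l$. Summing over the cubes, with $\sum k^{-2}<\infty$, we obtain
\[
 \#\{|h|_\infty<T:\|\alpha\cdot\Psi_l(h)\|<T^{-1}\ \forall l\}\gtrsim S^{2^j}T^{\sn(j-1)}.
\]

Davenport's shrinking lemma \cite[Lemma 12.6]{Da} says the following. Let $\mathcal L_1,\dots,\mathcal L_\sn$ be real linear forms with symmetric matrix, let $a>1$, and let $n(z)$ count the $x\in\Z^\sn$ with $|x|_\infty<az$ and $\|\mathcal L_l(x)\|<z/a$ for all $l$. Then $n(z_2)\lesssim_\sn(z_2/z_1)^\sn n(z_1)$ for $0<z_1\le z_2\le1$. Apply it to $h_1,\dots,h_{j-1}$ in turn, with $z_1/z_2=L/T$. This gives
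\begin{equation}\label{count}
 \#\{|h|_\infty<L:\|\alpha\cdot\Psi_l(h)\|<L^{j-1}T^{-j}\ \forall l\}\gtrsim S^{2^j}L^{\sn(j-1)}.
\end{equation}

Suppose that the matrix $(\Psi_l(h))_l$ has rank $d'$ for one of these $h$. Its entries are $O(L^{j-1})$. Cramer's rule gives the second alternative, with $q$ the absolute value of a nonzero minor.

Otherwise all these $h$ lie on the complex cone where the rank is less than $d'$. That cone meets the diagonal $h_1=\dots=h_{j-1}$ in the singular set of the hypothesis. Each of its components contains $0$, so by the affine dimension theorem it has codimension at least $\kappa$. It therefore has $O(L^{\sn(j-1)-\kappa})$ integer points of size less than $L$. Now \eqref{count} gives the first alternative.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Weyl}]
We descend through the degrees, in the spirit of Browning and Heath-Brown \cite{BHB}. Define
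\[
 b_w=0,\qquad b_{j-1}=j(d+b_j)+2,\qquad C_*=w(b_0+1).
\]
These numbers do not depend on $m$. Choose $m$ by Lemma~\ref{codim} with $\kappa=(d+2)2^wC_*$, and put $L=H_N(\theta)^{1/C_*}$. We must show $|\widehat\K_N(\theta)|\lesssim L^{-\kappa/2^w}$, and may assume that $L$ is large. Since $H_N\le N^w$, we have $N\ge L^{b_0+1}$. Consider the statements
\[
 (*_j)\qquad\text{some }q\le L^{b_j}\text{ satisfies }N^{w_i}\|q\theta_i\|\le L^{b_j}\text{ whenever }w_i>j .
\]
Here $(*_w)$ is true and $(*_0)$ is false. Fix $j$ such that $(*_j)$ holds, with modulus $q$, and $(*_{j-1})$ fails.

Let $T=\lfloor NL^{-b_j}\rfloor$, so that $T\ge L$ and $qT\le N$. Split $[N]^\sn$ into $O((N/T)^\sn)$ sets $x_0+q\mathcal B$, where $x_0\in[N]^\sn$ and $\mathcal B\subset[0,T)^\sn$ is a box. For $w_i>j$ write $\theta_i=a_i/q+\beta_i$ with $|\beta_i|\le L^{b_j}N^{-w_i}/q$. Modulo $1$,
\[
 \sum_{w_i>j}\theta_i\Phi^i(x_0+qy)=\text{const}+G_0(y/T),\qquad
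 G_0(u)=\sum_{w_i>j}\beta_i\big(\Phi^i(x_0+qTu)-\Phi^i(x_0)\big).
\]
The coefficients of $G_0$ are $O(L^{b_j}T/N)=O(1)$. After a smooth periodic extension we may write $\ee(G_0(u))=\sum_{\xi\in\Z^\sn}c_\xi\ee(\xi\cdot u/2)$ on $[0,1]^\sn$, with $|c_\xi|\lesssim_A(1+|\xi|)^{-A}$ for every $A$. The terms with $|\xi|_\infty>L$ contribute $O(L^{-\kappa})$. It remains to bound
\begin{equation}\label{rest}
 T^{-\sn}\Big|\sum_{y\in\mathcal B}\ee\Big(\sum_{w_i\le j}\theta_i\Phi^i(x_0+qy)+\frac{\xi\cdot y}{2T}\Big)\Big|,\qquad|\xi|_\infty\le L .
\end{equation}

If $j\ge2$, apply Lemma~\ref{Birch} to the forms $\Phi^i$ of degree $j$, with $\alpha_i=q^j\theta_i$. Its hypothesis holds by Lemma~\ref{codim}. If the second alternative held with modulus $q'$, then $q'q^j$ would satisfy $(*_{j-1})$, by the definition of $b_{j-1}$ and because $L$ is large. So \eqref{rest} is $O(L^{-\kappa/2^j})$.

If $j=1$, the failure of $(*_0)$ gives an index $i$ with $w_i=1$ and $N\|q\theta_i\|>L^{b_1+2}$. Hence $\|q\theta_i\|\ge2L/T$. The form $\Phi^i$ is an alternating sum of $2m$ variables, and \eqref{rest} is a product of geometric sums. Each of these $2m$ variables has frequency at distance at least $L/T$ from $\Z$. Thus \eqref{rest} is at most $L^{-2m}\le L^{-\kappa}$.
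\end{proof}

\section{A moment inequality for positive operators}\label{moment}

Fix an integer $v\ge2$. The next inequality is modelled on the noncommutative Rosenthal inequality \cite{JX03}, but needs no filtration.

\begin{proposition}\label{Ros}
Let $a_1,\dots,a_n,b_1,\dots,b_n$ be positive elements of $\N\cap L_1(\N)$, and put $H_j=\sum_{l>j}a_l$. Then
\[
 \Big\|\sum_ja_j\Big\|_v^v\lesssim_v\Big\|\sum_jb_j\Big\|_v^v+\sum_j\|a_j\|_v^v+\sum_j\big|\tau\big((a_j-b_j)H_j^{v-1}\big)\big| .
\]
\end{proposition}

\begin{proof}
\emph{Step 1.} For positive $x,y\in\N\cap L_1(\N)$ we claim that
\begin{equation}\label{word}
 \tau((x+y)^v)\le\tau(y^v)+2^v\big(\tau(x^v)+\tau(xy^{v-1})\big).
\end{equation}
A word in $x,y$ that contains $x$ has the same trace as a product $\prod_ix^{1/2}y^{n_i}x^{1/2}$ with $\sum_i(n_i+1)=v$. Put $\alpha=v/(n_i+1)\in[1,v]$. The Araki--Lieb--Thirring inequality \cite{Ko} gives
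\[
 \|x^{1/2}y^{n_i}x^{1/2}\|_\alpha^\alpha\le\tau(x^\alpha y^{v-\alpha})\le\tau(x^v)+\tau(xy^{v-1}).
\]
For the second inequality, integrate $\xi^\alpha\eta^{v-\alpha}\le\xi^v+\xi\eta^{v-1}$ against the positive measure $\tau(e^x(d\xi)e^y(d\eta))$ formed from the spectral measures. H\"older's inequality now proves \eqref{word}.

\emph{Step 2.} We claim that
\begin{equation}\label{tri}
 \sum_j\tau(b_jH_j^{v-1})\lesssim_v\Big\|\sum_jb_j\Big\|_v\|H_0\|_v^{v-1}.
\end{equation}
This follows from the multilinear Doob inequality of \cite{HLRW}. That paper also mentions an approach by triangular truncation, and we give a proof of this kind.

Let $\mathsf a$ be the column $(a_l^{1/2})_l$ and $\mathsf b$ the row $(b_j^{1/2})_j$. Let $\mathcal T$ keep the matrix entries $(l,j)$ with $l>j$. It is bounded on $L_p(M_n\otimes\N)$ for $1<p<\infty$, uniformly in $n$; see \cite{PX}. Define $X_1=\mathcal T(\mathsf{ab})$ and $X_{i+1}=\mathcal T(\mathsf{aa}^*X_i)$. For $l>j$, the $(l,j)$ entry of $X_i$ is $a_l^{1/2}H_j^{i-1}b_j^{1/2}$. The left side of \eqref{tri} is therefore the trace of $X_1^*X_{v-1}$. By H\"older's inequality,
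\[
 \|X_1\|_v^2\lesssim\|H_0\|_v\Big\|\sum_jb_j\Big\|_v,\qquad
 \|X_i\|_{v/i}\lesssim\|H_0\|_v^{i-1}\|X_1\|_v\quad(i\le v-1).
\]
This proves \eqref{tri}.

Finally, sum \eqref{word} with $x=a_j$ and $y=H_j$, use \eqref{tri}, and absorb $\|H_0\|_v^{v-1}$ by Young's inequality.
\end{proof}

We pass from moments to maximal inequalities by the following criterion. Its selection of projections goes back to Cuculescu; compare \cite[Lemma 3.2]{HLRW}.

\begin{lemma}\label{crit}
Let $\mu_1,\dots,\mu_n$ be finitely supported probability measures on $\Gamma$. Suppose that
\[
 \Big\|\sum_j\pi(\wt\mu_j)e_j\Big\|_v^v\le C_1\sum_j\tau(e_j)
\]
for all mutually orthogonal projections $e_j$ of finite trace. Then $(\pi(\mu_j))_j$ has strong type $p$ for $v'<p<\infty$, with a constant depending only on $C_1,v,p$.
\end{lemma}

\begin{proof}
Let $0\le f\in L_{v'}$, $x_j=\pi(\mu_j)f$ and $\lambda>0$. Define successively $p_j=1-\sum_{l<j}e_l$ and $e_j=1_{(\lambda,\infty)}(p_jx_jp_j)$. Then $e=1-\sum e_j$ satisfies $ex_je\le\lambda$ for all $j$. With $\sigma=\tau(1-e)<\infty$,
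\[
 \lambda\sigma\le\sum_j\tau(e_jx_j)=\tau\Big(f\sum_j\pi(\wt\mu_j)e_j\Big)\le\|f\|_{v'}(C_1\sigma)^{1/v}.
\]
This is weak type $v'$. Interpolate with $L_\infty$.
\end{proof}

\section{The localized maximal estimate}\label{local}

From now on $\pi$ is an arbitrary action on $\N$, and $I_s=[4^s,4^{s+1})\cap\Z$.

\begin{proposition}\label{loc}
For $1<p<\infty$ and $s\ge1$,
\[
 \|(\pi(K_{2^k})f)_{k\in I_s}\|_{L_p(\N;\ell_\infty)}\lesssim s\|f\|_p .
\]
\end{proposition}

\begin{proof}
Choose $v$ with $v'<p$. We may assume that $s$ is large. We will choose an integer $M\lesssim s$ and verify the hypothesis of Lemma~\ref{crit} on each residue class $I\subset I_s$ modulo $M$. Summing over the classes then proves the proposition.

Let $(e_k)_{k\in I}$ be orthogonal projections with $\sigma=\sum\tau(e_k)<\infty$. Put
\[
 a_k=\pi(\wt K_{2^k})e_k,\qquad b_k=\pi(\wt K_{2^{4^s}})e_k,\qquad\mu_k=K_{2^k}-K_{2^{4^s}} .
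\]
Since $0\le a_k\le1$ and $0\le\sum b_k\le1$, the first two terms in Proposition~\ref{Ros} are at most $\sigma$. Moreover
\[
 \tau((a_k-b_k)H_k^{v-1})=\tau\big(e_k\,\pi(\mu_k)(H_k^{v-1})\big),\qquad\|e_k\|_2\le\sigma^{1/2}.
\]
There are $O(4^{vs})$ tuples of $v$ indices in $I$. It therefore suffices to prove
\begin{equation}\label{prod}
 \|\pi(\mu_k)(a_{l_1}\cdots a_{l_{v-1}})\|_2\lesssim4^{-vs}\sigma^{1/2}
\end{equation}
for all $l_1,\dots,l_{v-1}\in I$ larger than $k$, with repetitions allowed.

As in Bourgain's argument, we approximate the factors with increasing precision. Let $R_1=4^{vs}$ and $R_{i+1}=4^{vs}(R_1\cdots R_i)^{2C_0}$. Proposition~\ref{dec}, with $N=2^{l_i}$ and $R=R_i$, gives $a_{l_i}=a_i'+a_i''$, where
\[
 a_i'=\sum_{q\le R_i^{C_0}}\pi(\varphi_{i,q})e_{l_i},\qquad\|a_i'\|_\infty\le R_i^{2C_0},\qquad\|a_i''\|_2\le R_i^{-1}\sigma^{1/2}.
\]
Each term of the sum in
\[
 a_{l_1}\cdots a_{l_{v-1}}-a_1'\cdots a_{v-1}'=\sum_ia_1'\cdots a_{i-1}'\,a_i''\,a_{l_{i+1}}\cdots a_{l_{v-1}}
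\]
has $L_2$ norm at most $4^{-vs}\sigma^{1/2}$.

Put $R=(R_1\cdots R_{v-1})^{C_0}$, so that $\log R\lesssim s$. The product $a_1'\cdots a_{v-1}'$ is a sum of at most $R$ terms $h=h_1\cdots h_{v-1}$ with $h_i=\pi(\varphi_{i,q_i})e_{l_i}$. Let $q=q_1\cdots q_{v-1}\le R$. Since $\pi(y)$ is multiplicative, we can telescope $\pi(y)h-h$ for $y\in\Gamma_q$. Estimate the differenced factor in $L_2$ and the others in $L_\infty$. As $l_i\ge k+M$, this gives $[h]_{q,2^{k+M}}\le vR\sigma^{1/2}$ in $L_2$.

By \eqref{equi}, $\|\mu_k^{(q)}\|_1\lesssim R2^{-4^s}$. Lemma~\ref{cancel} now yields
\[
 \|\pi(\mu_k)(a_1'\cdots a_{v-1}')\|_2\lesssim R^3\big(2^{-4^s}+2^{-M}\big)\sigma^{1/2}.
\]
Take $M=\lceil\log_2(4^{vs}R^3)\rceil$. Then $M\le4^s$ for large $s$, and \eqref{prod} follows.
\end{proof}

\section{Maximal estimates for the major-arc approximations}\label{major}

For $s\ge6$ we have
\begin{equation}\label{size}
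 2^sQ_s^2\le2^{4^s/4}.
\end{equation}
Define $\Pi_{5,k}=0$ and, for $s\ge6$,
\[
 \Pi_{s,k}=U_{Q_s,2^{k-s}},\qquad\Delta_{s,k}=\Pi_{s,k}-\Pi_{s-1,k},\qquad\Omega_{s,k}=\delta_0-\Pi_{s,k}.
\]
For every $k\ge4^6$,
\begin{equation}\label{split}
 \delta_0=\sum_{s\ge6}1_{k\in I_s}\Omega_{s,k}+\sum_{s\ge6}1_{k\ge4^s}\Delta_{s,k}.
\end{equation}
Corollary~\ref{cor}(a) gives
\begin{equation}\label{small}
 \|K_N*\Omega_{s,k}\|_*+\|K_N*\Delta_{s,k}\|_*\lesssim2^{-cs}\qquad(N\ge2^k).
\end{equation}

\subsection{$L_p$-estimates}
The next lemma is an operator-valued shifted maximal inequality. A scalar inequality of this kind is also used in \cite{IMMS}.

\begin{lemma}\label{shift}
For $1<p<\infty$ and $s\ge6$,
\[
 \|(\pi(K_{2^k}*\Pi_{s,k})f)_{k\ge4^s}\|_{L_p(\N;\ell_\infty)}\lesssim s\|f\|_p .
\]
\end{lemma}

\begin{proof}
Write $Q=Q_s$ and $V_t=V_{Q,t}$, and choose $v$ with $v'<p$. Split the scales into residue classes modulo $s+5$. It suffices to verify the hypothesis of Lemma~\ref{crit} for scales $k_1<\dots<k_n$ in one class.

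We may assume that $\pi$ is left translation on $\ell_\infty(\Gamma)\overline\otimes\N$. Indeed, given projections $e_j\in\N$, apply that case to $e_j'(x)=1_{B(t)}(x)\pi(x^{-1})e_j$. If $\mu$ is supported in $B(u)$, then $\mu*e_j'(x)=\pi(x^{-1})\pi(\mu)e_j$ on $B(t-u)$. Divide by $\#B(t)$ and let $t\to\infty$.

Put $t_j=2^{k_j-s}$ and $k_{n+1}=k_n+s+5$. Then $t_{j+1}\ge32\cdot2^{k_j}$ and $2^{k_j}\ge Q$. We construct increasingly coarse partitions $\mathcal P_j$ of $\Gamma$, in the manner of Christ's cubes. Every atom $A\in\mathcal P_j$ will have a centre $z$ with
\[
 B_Q(t_j/4)z\subset A\subset B_Q(2t_j)z .
\]
Start from the singletons. In each coset of $\Gamma_Q$, take a maximal set of points at mutual distance greater than $t_j$, for the metric $|x'x^{-1}|$. Assign each previous atom to a point of this set nearest to its centre. The two inclusions follow from $t_j\ge32t_{j-1}$.

Let $\E_j$ denote averaging over the atoms of $\mathcal P_j$. By doubling, for $G\ge0$,
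\[
 \E_jG\lesssim V_{4t_j}*G,\qquad V_{t_j}*G\lesssim\E_j(V_{5t_j}*G).
\]
Given orthogonal projections $e_j$ with $\sigma=\sum\tau(e_j)<\infty$, put
\[
 a_j=\E_j(V_{5t_j}*\wt K_{2^{k_j}}*e_j),\qquad b_j=\E_{j+1}a_j .
\]
Then $\Pi_{s,k_j}*\wt K_{2^{k_j}}*e_j\lesssim a_j\le1$ and $\sum\|a_j\|_v^v\le\sigma$. Since $H_j$ is $\mathcal P_{j+1}$-measurable, the last term in Proposition~\ref{Ros} vanishes. It remains to show $\|\sum b_j\|_v^v\lesssim\sigma$.

We have $b_j\lesssim V_{5t_{j+1}}*\wt K_{2^{k_j}}*e_j$. Suppose that $x\in[2^{k_j}]^r$ is congruent to $x_0\in[Q]^r$ modulo $Q$. Then $g(x)^{-1}g(x_0)\in B_Q(Ct_{j+1})$, and hence
\[
 V_{5t_{j+1}}*\delta_{g(x)^{-1}}\lesssim V_{Ct_{j+1}}*\delta_{g(x_0)^{-1}}.
\]
Each residue class has density at most $(2/Q)^r$ in $[2^{k_j}]^r$. Therefore $b_j\lesssim V_{Ct_{j+1}}*\wt K_Q*e_j$. Lemma~\ref{HL} and \eqref{dual} give
\[
 \Big\|\sum_jb_j\Big\|_v^v\lesssim\Big\|\wt K_Q*\sum_je_j\Big\|_v^v\le\sigma .\qedhere
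\]
\end{proof}

\subsection{$L_2$-estimates}

\begin{proposition}\label{L2}
Let $f\in L_2(\N)$ and $s\ge6$.
\begin{enumerate}
\item[(i)] $\|(\pi(K_{2^k}*\Omega_{s,k})f)_{k\in I_s}\|_c\lesssim2^{-cs/2}\|f\|_2$.
\item[(ii)] There is $f_s\in L_2(\N)$ such that
\[
 \|f_s\|_2^2+\sum_{k\ge4^s}\|\pi(K_{2^k}*\Delta_{s,k})f-\pi(U_{Q_s,2^k})f_s\|_2^2\lesssim2^{-cs}\|f\|_2^2 .
\]
\item[(iii)] $\sum_{k\ge0}\|(\pi(K_N-K_{2^k})f)_{2^k\le N<2^{k+1}}\|_c^2\lesssim\|f\|_2^2$.
\end{enumerate}
\end{proposition}

The proof uses two square function estimates. Both rest on Schur's test, in the form
\begin{equation}\label{schur}
 \sum_j\|\pi(E_j)f\|_2^2\le\Big(\sup_j\sum_l\|E_j*\wt E_l\|_*\Big)\|f\|_2^2 .
\end{equation}
In both lemmas $s\ge6$ and $0<\eps\le2^{-cs}$.

\begin{lemma}\label{sq1}
Let $(E_k)$ be kernels indexed by a set of positive integers, with $E_k$ supported in $B(C2^k)$. Suppose that
\[
 [\wt E_k]_{Q_s,2^{k-s}}\lesssim1,\qquad\|E_k\|_*\lesssim\eps,\qquad\sum_k\|E_k^{(Q_s)}\|_1\lesssim\eps .
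\]
Then $\sum_k\|\pi(E_k)f\|_2^2\lesssim\eps^2\log(2/\eps)\|f\|_2^2$.
\end{lemma}

\begin{proof}
Choose $\omega_k$ supported in $B(C2^k)$ with $\omega_k^{(Q_s)}=E_k^{(Q_s)}$ and $\|\omega_k\|_1=\|E_k^{(Q_s)}\|_1$. Subtracting $\omega_k*U_{Q_s,2^k}$ from $E_k$ preserves the hypotheses, and changes the square function by $O(\eps\|f\|_2)$. We may thus assume $E_k^{(Q_s)}=0$. For $k<l$, Lemma~\ref{cancel} gives $\|E_k*\wt E_l\|_*\lesssim\min\{\eps^2,2^{s+k-l}\}$. Apply \eqref{schur}, noting that $s\lesssim\log(2/\eps)$.
\end{proof}

\begin{lemma}\label{sq2}
Let $k_j\le k_j'$ be elements of $I_s$ with $k_j'\le k_{j+1}$ and $k_j<k_{j+1}$. Let $N_j\in[2^{k_j},2^{k_j+1}]$ and $N_j'\in[2^{k_j'},2^{k_j'+1}]$. Suppose that the kernels
\[
 E_j=K_{N_j'}*\Omega_{s,k_j'}-K_{N_j}*\Omega_{s,k_j}
\]
satisfy $\|E_j\|_*\lesssim\eps$. Then $\sum_j\|\pi(E_j)f\|_2^2\lesssim\big(\eps^2\log(2/\eps)+2^{-ck_1/4}\big)\|f\|_2^2$.
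\end{lemma}

\begin{proof}
Let $j<l$. The kernel $E_j$ is supported in $B(C2^{k_j'})$, and \eqref{equi} gives $\|E_j^{(q)}\|_1\lesssim qQ_s2^{s-k_j}$ for every $q$. The kernel $\wt E_l$ is a signed sum of two kernels $\wt K_N$ with $N\ge2^{k_l}$ and two kernels $\varphi$ with $[\varphi]_{Q_s,2^{k_l-s}}\lesssim1$. Apply Corollary~\ref{cor}(b) to the first two and Lemma~\ref{cancel} to the others. Using \eqref{size} and $k_l-k_j'\ge l-j-1$, we get
\[
 \|E_j*\wt E_l\|_*\lesssim\min\big\{\eps^2,\ 2^{-ck_1/2}+2^{-c(l-j-s)}\big\}.
\]
There are at most $4k_1$ indices, so \eqref{schur} gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{L2}]
(i) We use the Rademacher--Menshov decomposition. Put $F_k=K_{2^k}*\Omega_{s,k}$. For $k\in I_s$, the kernel $F_k-F_{4^s}$ is a sum of differences $F_{4^s+(j+1)2^i}-F_{4^s+j2^i}$ with both indices in $I_s$. At most one difference occurs for each $0\le i\le2s+1$. For fixed $i$, Lemma~\ref{sq2} applies to these differences with $\eps=2^{-cs}$, by \eqref{small}. Hence the column norm in (i) is $O(s^{3/2}2^{-cs}\|f\|_2)$.

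(ii) Write $Q=Q_s$, $G_k=K_{2^k}*\Delta_{s,k}$ and $k_*=4^s/2$. By \eqref{equi} and \eqref{size}, $G_k^{(Q)}$ has a limit $G_\infty$ as $k\to\infty$, and
\[
 \|G_k^{(Q)}-G_\infty\|_1\lesssim2^{4^s/4-k}.
\]
Add to $G_{k_*}$ a kernel supported in $B(CQ)$, of $\ell_1$ norm $O(2^{-4^s/4})$, to obtain a kernel $\Theta$ with $\Theta^{(Q)}=G_\infty$. Then $\Theta$ is supported in $B(C2^{k_*})$ and $\|\Theta\|_1\lesssim1$. By \eqref{small}, $\|\Theta\|_*\lesssim2^{-cs}$.

Lemma~\ref{sq1} applies to $E_k=G_k-\Theta*U_{Q,2^k}$, $k\ge4^s$, with $\eps=2^{-cs}$. By \eqref{inv},
\[
 \sum_{k\ge4^s}\|\Theta*U_{Q,2^k}-U_{Q,2^k}*\Theta\|_1\lesssim2^{-4^s/2}.
\]
So $f_s=\pi(\Theta)f$ has the required properties.

(iii) For $1\le\ell\le k$ and $0\le i<2^\ell$, let
\[
 D_k^{\ell,i}=K_{2^k+(i+1)2^{k-\ell}}-K_{2^k+i2^{k-\ell}}.
\]
Each $K_N-K_{2^k}$ is a sum of such kernels, at most one for each $\ell$. We claim that, for fixed $\ell$ and $i$, the kernels $D_k=D_k^{\ell,i}$ satisfy
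\begin{equation}\label{short}
 \Big(\sum_{k\ge\ell}\|\pi(D_k)f\|_2^2\Big)^{1/2}\lesssim\ell^{3/2}2^{-\ell}\|f\|_2 .
\end{equation}
Given this, Minkowski's inequality bounds the square root of the sum in (iii) by a constant times $\sum_\ell2^{\ell/2}\ell^{3/2}2^{-\ell}\|f\|_2$, as required.

Since $\|D_k\|_1\lesssim2^{-\ell}$, the terms of \eqref{short} with $k<C_1\ell$ are acceptable, where $C_1=\max\{4^6,8/c\}$. For the others, convolve $D_k$ with \eqref{split}. By \eqref{small}, the kernels $D_k*\Delta_{s,k}$ and $D_k*\Omega_{s,k}$ have $\|\cdot\|_*$ norm $O(\eps_s)$, where $\eps_s=\min\{2^{-\ell},2^{-cs}\}$. They occur only for $k\ge\max\{4^s,C_1\ell\}$, and then
\[
 \|D_k^{(Q_s)}\|_1\lesssim Q_s2^{-k}\le2^{-k/2},\qquad 2^{-ck/4}\lesssim\eps_s^2 .
\]
Thus Lemma~\ref{sq1} applies to the first family, and Lemma~\ref{sq2}, with $k_j=k_j'$, to the second. Their total contribution to \eqref{short} is at most a constant times
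\[
 \sum_s\eps_s\log^{1/2}(2/\eps_s)\|f\|_2\lesssim\ell^{3/2}2^{-\ell}\|f\|_2 .\qedhere
\]
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Step 1: the maximal inequality on the universal group.} The scales $k<4^6$ are finite in number. For the others, \eqref{split} writes $(\pi(K_{2^k})f)_k$ as the sum over $s\ge6$ of the families
\[
 \big(1_{k\in I_s}\pi(K_{2^k}*\Omega_{s,k})f\big)_k
 \quad\text{and}\quad
 \big(1_{k\ge4^s}\pi(K_{2^k}*\Delta_{s,k})f\big)_k .
\]
Both are linear in $f$. By Proposition~\ref{loc} and Lemma~\ref{shift}, they map $L_{p_0}$ to $L_{p_0}(\N;\ell_\infty)$ with norm $O(s)$, for every $1<p_0<\infty$. By Proposition~\ref{L2}(i),(ii) and Lemma~\ref{HL}, they map $L_2$ to $L_2(\N;\ell_\infty)$ with norm $O(2^{-cs/2})$. For this last bound, split $f$ into self-adjoint parts and use that the kernels are real.

For each $1<p<\infty$, interpolation gives a bound that is summable in $s$. Since $K_N\le2^rK_{2^{k+1}}$ when $2^k\le N<2^{k+1}$, the whole family $(\pi(K_N))_N$ has strong type $p$.

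\emph{Step 2: convergence on $L_2$.} Let $f\in L_2$. For $2^k\le N<2^{k+1}$, write
\[
 \pi(K_N)f=\sum_{s\ge6}1_{k\ge4^s}\pi(U_{Q_s,2^k})f_s+\mathcal R_N .
\]
By \eqref{split} and Proposition~\ref{L2}, $(\mathcal R_N)$ is a sum of families whose column norms have total $O(\|f\|_2)$. The tails of each of these families tend to $0$ in column norm. Thus $\|(\mathcal R_N)\|_c\lesssim\|f\|_2$, and $(\mathcal R_N)$ is null.

Recall that $\|f_s\|_2\lesssim2^{-cs/2}\|f\|_2$. Lemma~\ref{HL} and \eqref{subadd} now show that
\[
 \|(\pi(K_N)f)_N\|_{wc}\lesssim\|f\|_2,\qquad
 \Big(\pi(K_N)f-\sum_{s\ge6}\mathsf E_{Q_s}f_s\Big)_N\ \text{is null}.
\]

\emph{Step 3: the original averages.} Lemma~\ref{lift} gives
\[
 A_{WN}f=W^{-r}\sum_{b\in\{1-W,\dots,0\}^r}\pi_b(K_N)\gamma(b)f .
\]
Let $N'=W\lceil N/W\rceil$. Then $A_Nf\le W^rA_{N'}f$ for $f\ge0$, so Step 1 proves (i). Also $\|A_Nf-A_{N'}f\|_2\lesssim N^{-1}\|f\|_2$, which is square summable. Hence Step 2 proves (ii) and (iii) for $p=2$.

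\emph{Step 4: convergence on $L_p$.} For $f\in L_1\cap\N$, the sequence $A_Nf$ converges in $L_2$ and is bounded in $L_1$ and in $\N$. It therefore converges in $L_p$. By density, $A_N$ converges strongly on $L_p$ to a contraction $A$.

Let $f\in L_p$ and $\eps>0$. For each $j$, choose $h_j\in L_1\cap\N$ sufficiently close to $f$ in $L_p$. By (i), Chebyshev's inequality and the case $p=2$, there is a projection $e_j$ with $\tau(1-e_j)<\eps2^{-j}$ such that
\[
 \sup_N\|e_j\,(A_N-A)(f-h_j)\,e_j\|_\infty\le2^{-j},\qquad\|((A_N-A)h_j)\,e_j\|_\infty\to0 .
\]
The projection $\bigwedge_je_j$ shows that $A_Nf\to Af$ b.a.u.

If $p>2$, use $|A_Nh|^2\le A_N|h|^2$ and (i) with exponent $p/2$. This allows us to omit the left factor $e_j$ above, so the convergence is almost uniform.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BL} V. Bergelson and A. Leibman, \emph{A nilpotent Roth theorem}, Invent. Math. 147 (2002), 429--470.
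\bibitem{Bi} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A 265 (1962), 245--263.
\bibitem{Bo} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989), 5--45.
\bibitem{BHB} T. D. Browning and D. R. Heath-Brown, \emph{Forms in many variables and differing degrees}, J. Eur. Math. Soc. 19 (2017), 357--394.
\bibitem{BM} Z. Buczolich and R. D. Mauldin, \emph{Divergent square averages}, Ann. of Math. 171 (2010), 1479--1530.
\bibitem{CHW} C. Chen, G. Hong and L. Wang, \emph{A noncommutative maximal inequality for ergodic averages along arithmetic sets}, preprint, 2024.
\bibitem{Da} H. Davenport, \emph{Analytic methods for Diophantine equations and Diophantine inequalities}, 2nd ed., Cambridge Univ. Press, 2005.
\bibitem{GH} I. Glazer and Y. I. Hendel, \emph{On singularity properties of convolutions of algebraic morphisms -- the general case}, arXiv:1811.09838.
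\bibitem{HLRW} G. Hong, W. Li, \'E. Ricard and L. Wang, \emph{Noncommutative maximal inequalities for polynomial ergodic averages}, arXiv:2610.06455.
\bibitem{HLW} G. Hong, B. Liao and S. Wang, \emph{Noncommutative maximal ergodic inequalities associated with doubling conditions}, Duke Math. J. 170 (2021), 205--246.
\bibitem{HR} G. Hong and \'E. Ricard, \emph{Failure of almost uniform convergence for noncommutative martingales}, arXiv:2402.08560.
\bibitem{HW} G. Hong and L. Wang, \emph{Pointwise convergence of noncommutative ergodic averages along the primes}, arXiv:2608.30339.
\bibitem{IMMS} A. D. Ionescu, \'A. Magyar, M. Mirek and T. Z. Szarek, \emph{Polynomial averages and pointwise ergodic theorems on nilpotent groups}, Invent. Math. 231 (2023), 1023--1140.
\bibitem{IMW} A. D. Ionescu, \'A. Magyar and S. Wainger, \emph{Averages along polynomial sequences in discrete nilpotent groups: singular Radon transforms}, arXiv:1204.6525.
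\bibitem{JX03} M. Junge and Q. Xu, \emph{Noncommutative Burkholder/Rosenthal inequalities}, Ann. Probab. 31 (2003), 948--995.
\bibitem{JX07} M. Junge and Q. Xu, \emph{Noncommutative maximal ergodic theorems}, J. Amer. Math. Soc. 20 (2007), 385--439.
\bibitem{Ko} H. Kosaki, \emph{An inequality of Araki--Lieb--Thirring (von Neumann algebra case)}, Proc. Amer. Math. Soc. 114 (1992), 477--481.
\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces}, Handbook of the geometry of Banach spaces, Vol. 2, North-Holland, 2003, 1459--1517.
\bibitem{Se} D. Segal, \emph{Polycyclic groups}, Cambridge Univ. Press, 1983.
\end{thebibliography}
\end{document}
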